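# Entropic stability and homological rigidity for dominated splittings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buzzi and Fisher proved that certain localized, $C^0$-small deformations of Anosov diffeomorphisms are entropy-conjugate to the original system. We prove entropic stability on any closed manifold, assuming only a dominated splitting along which measures of large entropy are robustly hyperbolic. The entropy and the entropy-conjugacy class are then determined by Lefschetz numbers. On a torus, the linear part is necessarily hyperbolic and the map is entropy-conjugate to it. For $C^\infty$ diffeomorphisms this settles Buzzi and Fisher's question on entropy-hyperbolic splittings: stability holds in the $C^\infty$ topology and can fail in any prescribed finite $C^r$ topology.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$. We abbreviate "measure of maximal entropy" to MME. Two systems are *entropy-conjugate* if they are Borel conjugate after removing from each an invariant Borel set on which the entropies of invariant measures are bounded away from the maximum. A diffeomorphism is *entropically $C^r$-stable* if it is entropy-conjugate to every $C^r$-close diffeomorphism.

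### Previous results

Buzzi and Fisher [BF] proved that a deformation of an Anosov diffeomorphism of $\mathbb T^d$ is entropy-conjugate to it under three conditions. The deformation must be $C^1$-small outside a few tiny balls, respect thin cones at a fixed scale, and violate hyperbolicity only at a tiny rate. They asked whether every entropy-hyperbolic dominated splitting gives finitely many ergodic MMEs and entropic stability [BF, Question 1].

Related results on constancy of entropy or uniqueness of the MME treat partially hyperbolic systems with an Anosov model. These include Shub's example [NY], one-dimensional centers [FPS], centers that split into controlled lines [CLPV], and, most recently, localized deformations with bounded central expansion [PRV].

Without such a model, the strongest results I know give finiteness and continuity:

- Buzzi, Crovisier and Sarig [BCS] obtain finitely many ergodic MMEs and symbolic models for strongly positively recurrent $C^{1+}$ diffeomorphisms.
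- Mongez, Pacifico and Poletti [MPP] prove finiteness and upper semicontinuity of the number of ergodic MMEs for certain centers that split into lines.
- Burguet, Liao and Tong [BLT] prove continuity of the entropy and upper semicontinuity of that number for $C^\infty$ diffeomorphisms satisfying an exterior growth condition. They do not assume domination.

### New results

Let $f$ have a dominated splitting $TM=E\oplus F$, with $s=\dim E$ and $u=\dim F$. Every $C^1$-close $g$ has a nearby splitting $E_g\oplus F_g$. Put
$$\alpha_n^g(x)=\log\|Dg^n|_{E_g(x)}\|,\qquad \beta^g_n(x)=\log\|(Dg^n|_{F_g(x)})^{-1}\|,$$
omitting the superscript when $g=f$. Both sequences are subadditive. Domination means that $\alpha_n+\beta_n<0$ everywhere for large $n$.

**Definition.** Let $1\le r\le\infty$. A map $f\in\mathrm{Diff}^r(M)$ with such a splitting has a *$C^r$ entropy gap* if $h:=h_{\rm top}(f)>0$ and there are $N\ge1$, $\chi>0$ and $h_*<h$ such that
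$$\int\alpha_N^g\,d\nu\le-\chi,\qquad \int\beta_N^g\,d\nu\le-\chi$$
for every $g$ that is $C^r$-close to $f$ and every ergodic $\nu$ with $h(g,\nu)>h_*$.

Let $\hat M\to M$ be the double cover of orientations of $F$, with deck involution $\tau$. Let $\hat f$ be the lift induced by $Df$. Writing $L$ for the Lefschetz number, set
$$\ell_n=\tfrac12(-1)^u\big(L(\hat f^n)-L(\tau\hat f^n)\big).$$
If $F$ is orientable, then $\ell_n=\pm L(f^n)$. By homotopy invariance, the sequence $(\ell_n)$ is the same for all diffeomorphisms $C^1$-close to $f$.

**Theorem A.** *Suppose $f$ has a $C^r$ entropy gap, where $1\le r\le\infty$.*

1. *The number $m$ of ergodic MMEs is finite and positive. The map $f$ is entropy-conjugate to a disjoint union of $m$ irreducible, strongly positively recurrent Markov shifts of entropy $h$, with periods $p_1,\dots,p_m$. Ergodic measures of large entropy are almost expansive: for some fixed $\varepsilon>0$, almost every orbit is $\varepsilon$-shadowed by no other orbit.*
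2. *For some $h''<h$,*
$$\ell_n=e^{nh}\sum_{i:\,p_i\mid n}p_i+O(e^{nh''}).$$
3. *Among diffeomorphisms with an entropy gap, the entropy-conjugacy class depends only on $(h;p_1,\dots,p_m)$, and hence only on $(\ell_n)$. The gap is $C^r$-open, and $f$ is entropically $C^r$-stable.*

**Theorem B.** *If $f\in\mathrm{Diff}^r(\mathbb T^d)$ has a $C^r$ entropy gap, then its linear part $A$ is hyperbolic and $f$ is entropy-conjugate to $A$. In particular, $h_{\rm top}(f)=h_{\rm top}(A)$ and $f$ has a unique MME.*

Say that $f$ satisfies **(H)** if $h>0$ and every ergodic MME has only negative exponents along $E$ and only positive exponents along $F$. Following [BF], the splitting is *entropy-hyperbolic* if $h^{u-1}(f)<h$ and $h^{s-1}(f^{-1})<h$. Here $h^k$ is the supremum of the topological entropies of $C^\infty$ $k$-disks.

**Theorem C.** *The map $f$ has a $C^1$ entropy gap in each of the following cases.*

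1. *It satisfies the hypotheses of the main theorem of [BF], with a sufficiently small threshold $t$. As in the proof given there, near-hyperbolicity is taken with multiplicative constant $1$.*
2. *For some $N$, we have $\sup\|\wedge^kDf^N\|<e^{Nh}$ for $0\le k<u$ and $\sup\|\wedge^kDf^{-N}\|<e^{Nh}$ for $0\le k<s$.*
3. *It satisfies (H) and is partially hyperbolic, with a dominated splitting of its center into lines.*

*If $f$ is $C^\infty$ and satisfies (H), then it has a $C^r$ entropy gap for all sufficiently large $r$, including $r=\infty$. This applies to every $C^\infty$ diffeomorphism with an entropy-hyperbolic splitting.*

**Theorem D.** *For every finite $r\ge1$, some $C^\infty$ diffeomorphism of $\mathbb T^3$ has an entropy-hyperbolic splitting and is not entropically $C^r$-stable.*

Theorems A, B and C(1) recover the theorem of [BF]. Theorems A and B require no closeness to an Anosov map, no localization, no near-hyperbolicity and no invariant foliations. For example, every $C^1$ diffeomorphism of $\mathbb T^4$ with a $2+2$ dominated splitting and $\sup\|Df^{\pm1}\|<e^h$ is entropy-conjugate to its linear part.

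Theorems B and C(3) also answer [MPP, Question 1] affirmatively. That question asks for uniqueness of the MME in a class of derived-from-Anosov maps of $\mathbb T^4$, for which (H) is proved in [MPP].

Counting hyperbolic periodic points homologically is classical for uniformly hyperbolic systems; compare [RS]. Here Yomdin's theory shows that the remaining periodic points contribute negligibly to $\ell_n$. A Markov model that is uniform under perturbation then carries the count from $C^\infty$ maps to $C^1$ maps.

**Conventions.** We write $S_n\psi=\sum_{i<n}\psi\circ g^i$ for the map $g$ under consideration. We use Misiurewicz's argument from the variational principle [KH, §4.5], which applies unchanged to converging maps:

**(M)** Suppose $g_j\to g$ uniformly, $n_j\to\infty$, and $Y_j$ is $(n_j,\varepsilon)$-separated for $g_j$. If the averages over $Y_j$ of the empirical measures of length $n_j$ converge to $\mu$, then $\mu$ is $g$-invariant and $h(g,\mu)\ge\limsup n_j^{-1}\log|Y_j|$.

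## 2. Shadowing

The next lemma is a form of the Liao–Gan shadowing lemma [Ga].

A triple of continuous functions $a,b$ and a number $\kappa>0$ is *admissible* if $a+b+2\kappa<0$ and, for some $N$, we have $a>\alpha_N/N$ and $b>\beta_N/N$.

The *jumps* of a sequence $(y_k)$ are $\delta_k=d(gy_k,y_{k+1})$. A point $z$ *follows* the sequence if $d(g^kz,y_k)\le\varepsilon$ for all its indices. Let $\Delta^+(y)$ and $\Delta^-(y)$ be the images under $\exp_y$ of the closed $\varepsilon$-balls of $F(y)$ and $E(y)$, respectively.

**Lemma 1.** *Given an admissible triple, the following hold for some small $\varepsilon$ and all $g$ that are $C^1$-close to $f$, with constants independent of $g$.*

*(i) Suppose $z,z'$ follow $(y_k)_{0\le k\le n}$, whose jumps are at most $\varepsilon$. Then $d_k=d(g^kz,g^kz')$ satisfies*
$$d_k\le C\max\Big\{d_0\,e^{\sum_{i<k}(a(y_i)+\kappa)},\ d_n\,e^{\sum_{k\le i<n}(b(y_i)+\kappa)}\Big\}.$$
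*The first term can be omitted if $z,z'\in\Delta^+(y_0)$. The second can be omitted if $g^nz,g^nz'\in\Delta^-(y_n)$.*

*(ii) Fix a continuous $\varphi\ge\max(a,b)+2\kappa$. Let $(y_k)$ be indexed by $I=\mathbb Z$, $[0,\infty)$ or $(-\infty,0]$. Suppose its jumps are sufficiently small and vanish outside a finite nonempty set $J\subset I$. Suppose also that $\sum_{i\in I'}\varphi(y_i)\le10\max|\varphi|$ for every finite interval $I'\subset I$ with an endpoint in $J$.*

*Then exactly one point $z$ follows the sequence, where we require $z\in\Delta^+(y_0)$ if $I=[0,\infty)$ and $z\in\Delta^-(y_0)$ if $I=(-\infty,0]$. Moreover,*
$$d(g^kz,y_k)\le C\max_{j\in J}\delta_je^{-\kappa|k-j|}.\tag{1}$$

*Proof.* Using Birkhoff sums for $f$, define norms on $E(x)$ and $F(x)$ respectively by
$$\sum_{n\ge0}e^{-S_na(x)}|Df^nv|,\qquad\sum_{n\ge0}e^{-S_nb(f^{-n}x)}|Df^{-n}v|.$$
These converge uniformly because $\alpha_n\le S_n(\alpha_N/N)+\text{const}$, and likewise for $\beta_n$. Take the maximum norm on $E\oplus F$. Then $\|Df|_E\|<e^a$ and $\|(Df|_F)^{-1}\|<e^b$.

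Given a small $\eta>0$, choose $\varepsilon$ and the neighborhood of $f$ so that, on the $\varepsilon$-ball,
$$\exp_{y_{k+1}}^{-1}\circ\, g\circ\exp_{y_k}=L_k+Q_k.$$
Here $L_k$ is linear and preserves the splitting, $\|L_k|_E\|\le e^{a(y_k)}$, $\|(L_k|_F)^{-1}\|\le e^{b(y_k)}$, $\operatorname{Lip}Q_k\le\eta$, and $\|Q_k(0)\|\le C\delta_k$.

(i) Let $\zeta_k$ be the difference of the two orbits in these charts. We always have $\|\zeta_{k+1}^E\|\le e^{a(y_k)+\kappa}\|\zeta_k\|$. If $\|\zeta_k^F\|\ge\|\zeta_k^E\|$, then also $\|\zeta_{k+1}^F\|\ge e^{-b(y_k)-\kappa}\|\zeta_k\|$. Hence the inequality $\|\zeta^F\|\ge\|\zeta^E\|$ persists forward in time, and where it holds we get the second bound. If it fails at time $k$, it fails at all earlier times, and we get the first bound. The two boundary cases follow as well.

(ii) Uniqueness follows from (i), applied at a time in $J$ on longer and longer intervals.

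For existence, assume some jump is nonzero. Set
$$\omega_{j,k}=\begin{cases}\exp\sum_{j\le i<k}(a(y_i)+\kappa),&k\ge j,\\ \exp\sum_{k\le i<j}(b(y_i)+\kappa),&k\le j,\end{cases}\qquad \omega_k=\max_{j\in J}\delta_j\omega_{j,k}.$$
Then $\omega_k\ge\delta_k$ and $e^{a(y_k)+\kappa}\le\omega_{k+1}/\omega_k\le e^{-b(y_k)-\kappa}$. Also, $\omega_k$ is bounded by the right side of (1).

The orbit equations are
$$\xi_{k+1}^E=L_k\xi_k^E+Q_k^E(\xi_k),\qquad \xi_k^F=L_k^{-1}\big(\xi_{k+1}^F-Q_k^F(\xi_k)\big),$$
with $\xi^E_0=0$ or $\xi_0^F=0$ in the one-sided cases. In the norm $\sup_k\|\xi_k\|/\omega_k$, the right sides define a map with Lipschitz constant $e^{-\kappa}+O(\eta)<1$ that moves $0$ a bounded distance. For small jumps it preserves a ball of fixed radius within the charts. Its fixed point is the required orbit. ∎

## 3. Measures of large entropy

In §§3–7, $f$ has a $C^r$ entropy gap. Let $\mathcal M$ be its set of MMEs.

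**Lemma 2.** *Ergodic measures of entropy greater than $h_*$ are almost expansive. If $g_j\to f$ in $C^r$ and $\nu_j$ is $g_j$-invariant with $\liminf h(g_j,\nu_j)\ge h$, then every limit of $(\nu_j)$ lies in $\mathcal M$.*

*Proof.* Replace $N$ by a multiple so that $\alpha_N+\beta_N<0$. Take $a=\alpha_N/N+\kappa$ and $b=\beta_N/N+\kappa$ with $\kappa$ small.

For $g$ near $f$ and ergodic $\nu$ of entropy greater than $h_*$, both $a+\kappa$ and $b+\kappa$ have negative integral. Birkhoff's theorem and Lemma 1(i) on $[-n,n]$ give almost expansivity at scale $\varepsilon$. Thus every finite partition $\mathcal P$ of diameter less than $\varepsilon$ generates for $\nu$.

Suppose $\nu_j\to\mu$, and choose $\mathcal P$ with $\mu(\partial\mathcal P)=0$. Then $\limsup h(g_j,\nu_j,\mathcal P)\le h(f,\mu)$. This proves the claim for ergodic $\nu_j$. It also shows that $\limsup_{g\to f}h_{\rm top}(g)\le h$.

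For general $\nu_j$, the ergodic components of entropy at most $h_*$ therefore have total weight tending to $0$. So $h(g_j,\nu_j)=h(g_j,\nu_j,\mathcal P)+o(1)$, and the claim follows. ∎

Hence $\mathcal M$ is nonempty and compact. Almost every ergodic component of an MME is an MME. In particular, MMEs give no mass to periodic points.

Put $c=\chi/(5N)$, with $N,\chi$ as in the definition. The sequence $\max(\alpha_n,\beta_n,-5cn)+5cn$ is nonnegative and subadditive. For each $\mu\in\mathcal M$, its integral divided by $n$ decreases to $0$ along $n=2^j$. By Dini's theorem, this is uniform on $\mathcal M$.

We can therefore fix an admissible triple and a **Lipschitz** function $\varphi$ such that
$$\varphi\ge\max(a+2\kappa,\,b+2\kappa,\,-5c),\qquad\int(\varphi+5c)\,d\mu<c/4\quad(\mu\in\mathcal M).\tag{2}$$
From now on, Lemma 1 and $\varepsilon$ refer to these choices. For $g$ near $f$, the norms in its proof give
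$$\alpha_n^g,\ \beta_n^g\le S_n\varphi-2\kappa n+\text{const}.\tag{3}$$

Define
$$q^+(x)=\sup_{n\ge1}S_n\varphi(x),\qquad q^-(x)=\sup_{n\ge1}S_n\varphi(g^{-n}x),\qquad\Lambda_g=\{q^+,q^-\le-3c\}.$$
For $g=f$, also put $\Lambda^*=\{q^+,q^-\le-4c\}$. The maximal ergodic inequality for $\varphi+5c$, applied in both time directions, gives
$$\mu(\Lambda^*)>1/2\qquad(\mu\in\mathcal M).\tag{4}$$

**Lemma 3.** *Let $g_j\to f$ in $C^1$ and $\nu_j\to\mu\in\mathcal M$. Suppose that either the $\nu_j$ are $g_j$-invariant, or they are averages of empirical measures of segments $x,\dots,g_j^{n_j-1}x$ with $q^-(x)\le0$, $q^+(g_j^{n_j}x)\le0$ and $n_j\to\infty$. Then, for every open set $W$,*
$$\liminf\nu_j(W\cap\Lambda_{g_j})\ge\mu(W\cap\Lambda^*).$$

*Proof.* Fix $\eta>0$. Put $\psi_j=(S_l\varphi/l+4c)^+$, using $g_j$. By (2) and Birkhoff's theorem, we can fix $l$ so that $\int\psi_j\,d\nu_j<\eta c$ for large $j$. There is $n_1$ such that, for $n>n_1$,
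$$S_n\varphi>-3c\quad\Longrightarrow\quad S_n\psi_j\ge cn.$$

Consider the points of $W$ whose forward and backward sums of lengths $1,\dots,n_1$ are all less than $-3c$. These are finitely many open conditions. So the lower limit of the $\nu_j$-measure of this set is at least $\mu(W\cap\Lambda^*)$.

By the maximal inequality, the points of this set for which a longer sum exceeds $-3c$ have measure at most $2\eta+o(1)$. For segments, we use the maximal inequality for finite sequences. It applies because the endpoint conditions allow us to truncate an offending sum at the ends of the segment, at every point except the first. ∎

## 4. Markov rectangles

The removal procedure below adapts Pinheiro's nested sets [Pi].

**Proposition 4.** *There is $n_0$ with the following property. Let $\mathcal O$ be a finite set with $f^n\mathcal O\cap\mathcal O=\emptyset$ for $1\le n\le n_0$. Then there is $\varrho>0$ such that every $g$ that is $C^1$-close to $f$ has disjoint Borel sets $R_o$, $o\in\mathcal O$, with union $R$, satisfying:*

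1. *$\Lambda_g\cap B(o,\varrho)\subset R_o\subset\{q^+,q^-<0\}$.*
2. *The set $X_g$ of points visiting $R$ infinitely often in both time directions is Borel conjugate to a Markov shift. Its graph is obtained by joining each ordered pair $o,o'\in\mathcal O$ by $t_{oo'}(n)<\infty$ paths of length $n$, for each $n$, all with disjoint interiors. Visits to $R_o$ correspond to visits to $o$.*
3. *There is an $(n,\varepsilon)$-separated set of $t_{oo'}(n)$ points of $R_o$ whose first return to $R$ occurs at time $n$.*

*Proof.* We choose constants $K,K',n_0$ independently of $\mathcal O$, then a small $\delta$, and then $\varrho$ and the neighborhood of $f$. Constants in $O(\delta)$ do not depend on $n_0$, $\mathcal O$, $g$ or orbit lengths. Let $C\ge1$ bound the constants of Lemma 1 and the Lipschitz constants of $g^{\pm1}$.

We use two facts repeatedly. First, the errors in (1) are summable, so shadowing across boundedly many jumps of size $O(\delta)$ changes every Birkhoff sum of $\varphi$ by $O(\delta)$. Second, $O(\delta)<\varepsilon$, so identities between shadowing points follow from uniqueness in Lemma 1(ii).

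**Step 1: brackets and links.** Define the compact sets
$$V_0^\pm=\bigcup_{o\in\mathcal O}\{x\in\Delta^\pm(o):d(x,o)\le\delta,\ q^\pm(x)\le-c\}.$$
For $x\in V_0^-$ and $y\in V_0^+$ at the same $o$, let $z=[x,y]$ be the point following the past of $x$ and the future of $y$. It lies within $K\delta$ of $o$ for a constant $K$, and $q^\pm(z)<0$. By uniqueness, the bracket is continuous and injective. We write $z^-=x$ and $z^+=y$.

Put $K'=2C^2(K+1)+1$. A *link* from $o$ to $o'$ is a pair $w=(y,n)$, of length $|w|=n\ge1$, such that
$$d(y,o)\le K'\delta,\qquad d(g^ny,o')\le K\delta,$$
$$S_k\varphi(y)\le0,\qquad S_k\varphi(g^{n-k}y)\le0\qquad(1\le k\le n).$$
For small $\delta$ and $g$ close to $f$, every link has length greater than $n_0$.

For $x\in V_0^+$ at $o'$, let $w\cdot x\in\Delta^+(o)$ be the point following
$$o,\ gy,\ \dots,\ g^{n-1}y,\ x,\ gx,\ \dots.$$
This defines a continuous map, whose image we denote by $\operatorname{im}w$. If $n_0$ is large, (1) bounds the shadowing error at times $k\ge n_0$ by $C^2(K+1)\delta$.

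If two links have the same length and endpoints and their orbit segments are $\varepsilon$-close, then they are $O(\delta)$-close by Lemma 1(i). They therefore define the same map. So there are finitely many maps of each length.

Now suppose $w\cdot x=w'\cdot x'$, where $w=(y,n)$ and $w'=(y',n+k)$.

- **(a)** If $k=0$, the segments are $O(\delta)$-close, so $w$ and $w'$ define the same map.
- **(b)** If $k>0$, then $w''=(g^ny',k)$ is a link and $x=w''\cdot x'$. Moreover, $w'\cdot v=w\cdot(w''\cdot v)$ whenever $w''\cdot v\in V_0^+$.

To check (b), note that the error bound gives $d(g^ny',x)\le2C^2(K+1)\delta$. Thus $w''$ starts within $K'\delta$ of $o'$. Its forward sums are at most $q^+(x)+O(\delta)<0$. Its terminal condition and backward sums are inherited from $w'$. The identities follow from uniqueness.

**Step 2: removal.** Inductively, call a link of length $n$ *accepted* if $\operatorname{im}w\subset V_{n-1}^+$. Obtain $V_n^+$ from $V^+_{n-1}$ by removing the images of all other links of length $n$. Let $V^+=\bigcap_nV_n^+$, a Borel set. We claim that, whenever $w\cdot x$ is defined,
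$$w\text{ accepted},\quad x\in V_k^+\quad\Longrightarrow\quad w\cdot x\in V_{|w|+k}^+.\tag{5}$$

For $k=0$ this follows from (a). Let $k>0$ and $n=|w|$. By induction, $w\cdot x\in V^+_{n+k-1}$. Suppose $w\cdot x\in\operatorname{im}w'$ with $|w'|=n+k$. The link $w''$ from (b) has $x\in V_k^+$ in its image, so it is accepted. By induction again,
$$\operatorname{im}w'=w\cdot\operatorname{im}w''\subset V^+_{n+k-1}.$$
Thus $w'$ is accepted, and $w\cdot x$ is not removed. This proves (5).

In particular, a link whose image meets $V^+$ is accepted and maps $V^+$ into $V^+$.

**Step 3: enough points survive.** We show that every $x_0\in V_0^+$ with $d(x_0,\mathcal O)\le\delta/2$ and $q^+(x_0)\le-2c$ lies in $V^+$.

Otherwise, tracing back the removals gives points $x_1,\dots,x_l$ and links $w_i$ of lengths $n_1>\dots>n_l>n_0$, with $x_{i-1},x_i\in\operatorname{im}w_i$ and $x_l\notin V_0^+$. Lemma 1(i) gives
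$$d(g^kx_{i-1},g^kx_i)\le O(\delta)\,e^{-\kappa(n_i-k)}\qquad(0\le k\le n_i).$$
The $n_i$ are distinct, so these bounds can be summed over $i$. We obtain $d(x_0,x_l)\le\delta/2$ if $n_0$ is large, and $S_k\varphi(x_l)\le-2c+O(\delta)$ for $1\le k\le n_l$.

Also $q^+(g^{n_l}x_l)\le-c+O(\delta)<0$, since $x_l\in\operatorname{im}w_l$. Hence $q^+(x_l)\le-c$ and $x_l\in V_0^+$, a contradiction.

Construct $V^-$ by reversing time, and write $x\cdot w$ for the corresponding action. Let $R_o$ be the set of brackets of points of $V^-$ and $V^+$ at $o$.

If $z\in\Lambda_g\cap B(o,\varrho)$, Lemma 1(ii) gives points $z^\pm\in\Delta^\pm(o)$ following its future and its past. They lie within $O(\varrho)$ of $o$ and satisfy $q^\pm(z^\pm)\le-3c+O(\varrho)$. For $\varrho\ll\delta$ they survive, so $z=[z^-,z^+]\in R_o$. This proves assertion 1.

**Step 4: coding.** A *return* is a pair $w=(z,n)$ with $z,g^nz\in R$. It is a link in both time directions, and
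$$z^+=w\cdot(g^nz)^+,\qquad(g^nz)^-=z^-\cdot w.$$
So it is accepted in both directions. For $x\in V^-$ and $y\in V^+$ at its respective endpoints, both brackets below lie in $R$, and
$$g^n[x,\,w\cdot y]=[x\cdot w,\,y].\tag{6}$$

Call two returns with the same length and endpoints *equivalent* if they define the same map. By Step 1, this holds exactly when their orbit segments are $\varepsilon$-close. The returns equivalent to $w$ start precisely at the points $[x,w\cdot y]$.

If an intermediate visit to $R$ splits $w$ into $w_1,w_2$, then $w\cdot y=w_1\cdot(w_2\cdot y)$. By (6), every equivalent return has an intermediate visit at the same time. So being a first return is a property of the class. Let $t_{oo'}(n)$ count the classes of first returns of length $n$ from $o$ to $o'$. Choosing representatives gives assertion 3.

Each point of $X_g$ determines a bi-infinite path in the graph. Two points with the same path have $O(\delta)$-close orbits, and hence coincide.

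Conversely, let $(w_i)_{i\in\mathbb Z}$ be first returns with matching endpoints. Compactness gives points $y_i\in V_0^+$ with $y_i=w_i\cdot y_{i+1}$. By (5), they lie in $V^+$. Similarly, there are $x_i\in V^-$ with $x_{i+1}=x_i\cdot w_i$. By (6), the points $[x_i,y_i]$ lie on one orbit, which realizes the path. The coding is thus a Borel bijection, which proves assertion 2. ∎

## 5. Counting orbits

We use Gurevich's theorem [Gu]: an irreducible countable Markov shift of finite entropy has at most one MME, and has one exactly when it is positive recurrent.

By compactness of $\mathcal M$, the set $\operatorname{Fix}(f^{n_0!})$ has an open neighborhood of measure less than $1/2$ for every MME. Cover its complement by finitely many balls $B(o,\varrho)$, each given by Proposition 4 with $\mathcal O=\{o\}$. By (4), every ergodic MME is carried by one of the resulting irreducible shifts. Thus there are finitely many ergodic MMEs, say $\mu_1,\dots,\mu_m$.

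Choose nonperiodic points $o_i\in\operatorname{supp}(\mu_i|_{\Lambda^*})$ on distinct orbits. From now on, apply Proposition 4 with $\mathcal O=\{o_1,\dots,o_m\}$. The open set $W=\bigcup_i B(o_i,\varrho)$ satisfies
$$\mu(W\cap\Lambda^*)>0\qquad(\mu\in\mathcal M).\tag{7}$$

Put
$$N_n(g)=\#\big(\operatorname{Fix}(g^n)\cap X_g\big),\qquad P_n(g)=\#\{x\in\operatorname{Fix}(g^n):S_n\varphi(x)\le0\}.$$
The points counted by $P_n$ are hyperbolic by (3), and $(n,\varepsilon)$-separated by Lemma 1(i). Those counted by $N_n$ satisfy $S_n\varphi<0$.

**Lemma 5.** *There are $C$ and $h'<h$ such that, for all $n$ and all $g$ near $f$,*
$$t_{oo'}(n)\le Ce^{nh'},\qquad 0\le P_n(g)-N_n(g)\le Ce^{nh'}.$$

*Proof.* Otherwise there are $g_j\to f$ and $n_j$ for which one of these counts exceeds $je^{n_j(h-1/j)}$. Each counts a separated set, so $n_j\to\infty$. By (M), the associated averaged empirical measures $\nu_j$ converge along a subsequence to an MME.

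Lemma 3 and (7) give $\liminf\nu_j(R)>0$. But $\nu_j(R)=1/n_j$ for first returns, and $\nu_j(R)=0$ for periodic orbits outside $X_{g_j}$. ∎

Let $t(n)$ be the matrix $(t_{oo'}(n))$. The usual determinant formula for the zeta function of a graph gives
$$D_g(z):=\det\Big(I-\sum_nt(n)z^n\Big)=\exp\Big(-\sum_nN_n(g)\frac{z^n}{n}\Big)$$
as power series. By Lemma 5, the functions $D_g$ are holomorphic on $\mathbb D=\{|z|<e^{-h'}\}$. They are bounded on its compact subsets, uniformly in $g$.

*Proof of Theorem A(1).* Take $g=f$. The measure $\mu_i$ charges $R_{o_i}$. By Gurevich's theorem, the vertices $o_i$ therefore lie in distinct irreducible components $\Sigma_i$. Each $\Sigma_i$ consists of the loops at $o_i$, has entropy $h$, and is positive recurrent. Thus
$$T_i(z)=\sum_nt_{o_io_i}(n)z^n\quad\text{satisfies}\quad T_i(e^{-h})=1.$$
By Lemma 5, $T_i$ has radius of convergence greater than $e^{-h}$. This is strong positive recurrence.

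By Lemmas 2 and 3 and (7), every ergodic measure of entropy close enough to $h$ charges some $R_{o_i}$, and so is carried by $\Sigma_i$. Hence $f$ is entropy-conjugate to $\bigsqcup_i\Sigma_i$. Almost expansivity was proved in Lemma 2. ∎

The period of $\Sigma_i$ is $p_i=\gcd\{n:t_{o_io_i}(n)>0\}$, and $D_f=\prod_i(1-T_i)$. By the triangle inequality, the zeros of $1-T_i$ in $|z|\le e^{-h}$ are the solutions of $(e^hz)^{p_i}=1$. They are simple because $zT_i'(z)>0$ there. Therefore
$$D_f(z)\Big/\prod_i\big(1-(e^hz)^{p_i}\big)\ \text{ is holomorphic and zero-free near }\{|z|\le e^{-h}\}.\tag{8}$$

## 6. The Lefschetz estimate

We use two standard forms of the Yomdin–Gromov reparametrization theorem [Yo, Gr]; see also [Bu1]. Let $Q=[0,1]^D$, and let $\|\cdot\|_q$ denote the supremum of the derivatives of orders $1,\dots,q$.

**(Y1)** If $\sigma:Q\to\mathbb R^D$ satisfies $\|\sigma\|_q\le K$ with $K\ge1$, then $\{|\sigma|\le1\}$ is covered by the images of at most $C(q,D)K^{D/q}$ maps $\theta:Q\to Q$ with $\|\sigma\circ\theta\|_1\le1$.

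**(Y2)** Let $\Phi:\mathbb R^D\to\mathbb R^D$ be $C^\infty$ with compact support, and let $q\ge1$ and $\gamma>0$. There are $\varepsilon',C>0$ such that every set $\{y:|\Phi^ky-\Phi^kx|\le\varepsilon',\ 0\le k\le n\}$ is covered by the images of at most $Ce^{\gamma n}$ maps $\theta:Q\to\mathbb R^D$ with $\|\theta\|_q\le1$ and $\|\Phi^n\circ\theta\|_q\le1$.

**Lemma 6.** *After increasing $h'<h$, every $C^\infty$ diffeomorphism $g$ in some $C^r$ neighborhood of $f$ satisfies $|\ell_n-P_n(g)|\le C_ge^{nh'}$.*

*Proof.* By Lemma 2 and (2), there is $0<h_1<h$ such that, for $g$ near $f$, every $g$-invariant measure with $\int\varphi\ge-3c$ has entropy at most $h_1$. By (M), at each fixed scale, separated subsets of
$$B_n=\{S_n\varphi\ge-3cn\}$$
have at most $e^{n(h_1+o(1))}$ points. Fix $\gamma>0$ and increase $h'$ so that $h_1+3\gamma<h'<h$. Below, $n$ is large and constants may depend on $g$.

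Embed $M$ in $\mathbb R^D$, with nearest-point projection $\operatorname{pr}$ on a small tubular neighborhood. Extend $g\circ\operatorname{pr}$ to a smooth compactly supported map $\Phi$, with Lipschitz constant at most $H$, where $H\ge2$. Put $\rho=H^{-2n}$, and let $G=\mathrm{id}-\Phi^n$ on the tubular neighborhood.

For $|v|\le\rho$, the map $g_v(x)=\operatorname{pr}(g^nx+v)$ is homotopic to $g^n$ through the maps $g_{tv}$. Its fixed points correspond bijectively to the solutions of $G(y)=v$, by $x=\operatorname{pr}y$. If $v$ is a regular value of $G$, they are nondegenerate, with index $\operatorname{sign}\det DG(y)$.

Lift the homotopy to $\hat M$, starting at $\hat g^n$. Put $\sigma(x)=1$ if the resulting lift of $g_v$ fixes the two points above $x$, and $\sigma(x)=-1$ if it exchanges them. The Lefschetz–Hopf formula gives
$$\ell_n=\sum_{x\in\operatorname{Fix}(g_v)}(-1)^u\,\sigma(x)\operatorname{ind}(g_v,x).\tag{9}$$

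**A value $v$ with few fixed points in $B_n$.** Let
$$Y=\{y:|G(y)|\le\rho,\ \operatorname{pr}y\in B_n\}.$$
This set lies within $\rho$ of $M$. So it is covered by $e^{n(h_1+o(1))}$ of the sets in (Y2).

Choose $q$ with $\rho^{-D/q}\le e^{\gamma n}$, which is a condition independent of $n$. Apply (Y2), and then apply (Y1) to each map $\rho^{-1}G\circ\theta$. This covers $Y$ by the images of at most $Ce^{nh'}$ maps $\theta$ with $\|G\circ\theta\|_1\le\rho$. By the area formula,
$$\int_{|v|\le\rho}\#\big(Y\cap G^{-1}(v)\big)\,dv\le Ce^{nh'}\rho^D.$$
By Sard's theorem, we can fix a regular value $v$ with $|v|\le\rho$ and $\#(Y\cap G^{-1}(v))\le Ce^{nh'}$.

**Continuation of the other fixed points.** Suppose $|G(y)|\le\rho$ and $x=\operatorname{pr}y$ satisfies $S_n\varphi(x)\le-cn$. We claim that $\|DG(y)^{-1}\|\le C$.

For $w\in\mathbb R^D$, put $\xi=D\operatorname{pr}_y(w)$, $\zeta=Dg^n_x\xi$ and $\eta=DG(y)w=w-\zeta$. The points $x,y,g^nx$ lie within $2\rho$ of one another. Continuity of the splitting of $g$ gives
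$$|\xi^E-\zeta^E|+|\xi^F-\zeta^F|\le C|\eta|+o(1)|\zeta|.$$
By (3), $|\zeta^E|\le o(1)|\xi^E|$ and $|\xi^F|\le o(1)|\zeta^F|$. Hence $|\zeta|\le C|\eta|$, and so $|w|\le C|\eta|$. This proves the claim.

A solution of $G(y)=tv$ in this region therefore continues in $t$ with speed at most $C\rho$. Over $0\le t\le1$, the value of $S_n\varphi\circ\operatorname{pr}$ changes by at most $CH^n\rho=o(1)$. Consequently, every solution with $\operatorname{pr}y\notin B_n$, at any $t$, lies on a unique branch of nondegenerate solutions defined on all of $[0,1]$. These branches are disjoint, and $S_n\varphi\circ\operatorname{pr}\le-2cn$ along them. Let $b_n$ be their number.

The product $\sigma\cdot\operatorname{ind}$ is constant along a branch. At $t=0$ the point is hyperbolic with unstable space $F_g$, so
$$\sigma=\operatorname{sign}\det(Dg^n|_{F_g}),\qquad\operatorname{ind}=(-1)^u\operatorname{sign}\det(Dg^n|_{F_g}).$$
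Each branch thus contributes $+1$ to (9), and $|\ell_n-b_n|\le Ce^{nh'}$.

Finally, the points counted by $P_n(g)$ that lie on no branch form a separated subset of $B_n$. So $0\le P_n(g)-b_n\le Ce^{nh'}$. ∎

## 7. Proofs of Theorems A and B

*Proof of Theorem A(2) and A(3).* Let $\mathcal U$ be an open $C^r$ neighborhood of $f$ on which the gap inequalities and Lemmas 5 and 6 hold. The function
$$Z(z)=\exp\Big(-\sum_n\ell_n\frac{z^n}{n}\Big)$$
is rational, since $\ell_n$ is an alternating sum of traces of $\hat f^n$ on the $(-1)$-eigenspaces of $\tau$ in homology. We claim that
$$D_g/Z\ \text{ is holomorphic and zero-free on }\mathbb D\text{ for every }g\in\mathcal U.\tag{10}$$

For smooth $g$, this follows from Lemmas 5 and 6. For general $g$, take smooth $g_j\to g$ in $\mathcal U$. By Montel's theorem, we may assume $D_{g_j}\to D_\infty$ locally uniformly on $\mathbb D$. By the maximum principle, $D_{g_j}/Z$ also converges locally uniformly. Its limit equals $1$ at $0$, so $D_\infty/Z$ is holomorphic and zero-free by Hurwitz's theorem.

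For each $n$, the numbers $N_n(g_j)$ converge to the corresponding coefficient $N_n^\infty$ of $-\log D_\infty$. The points counted by $N_n(g)$ are hyperbolic and have $S_n\varphi<0$, so they persist. The points counted by $N_n(g_j)$ are uniformly separated, so they accumulate on distinct points counted by $P_n(g)$. With Lemma 5, this gives
$$N_n(g)\le\liminf_jP_n(g_j)\le N_n^\infty+Ce^{nh'},\qquad N_n^\infty\le P_n(g)\le N_n(g)+Ce^{nh'}.$$
Thus $D_g/D_\infty$ is holomorphic and zero-free on $\mathbb D$, which proves (10).

By (8) and (10), the function $Z(z)/\prod_i(1-(e^hz)^{p_i})$ has a holomorphic logarithm on a disk of radius greater than $e^{-h}$. Cauchy's estimates give A(2).

Similarly, (10) shows that $\limsup n^{-1}\log N_n(g)=h$ for every $g\in\mathcal U$. These periodic points are separated, so $h_{\rm top}(g)\ge h>h_*$. Hence every $g\in\mathcal U$ has a $C^r$ entropy gap.

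Formula A(2) determines $h$ and, by Möbius inversion, the multiset $\{p_i\}$. Irreducible strongly positively recurrent Markov shifts of equal entropy and period are entropy-conjugate [BBG]. With A(1), this gives the classification in A(3). Stability follows because $(\ell_n)$ is constant on $\mathcal U$. ∎

*Proof of Theorem B.* If $F$ were not orientable, then $\hat M$ would be a torus and $\tau$ a translation. This would give $\ell_n=0$, contrary to A(2). Hence
$$|\ell_n|=|\det(I-A^n)|=(1+o(1))\,e^{nh_{\rm top}(A)}\,Q_n,\qquad Q_n=\prod_{|\lambda|=1}|1-\lambda^n|,$$
where the product is over eigenvalues of $A$.

Restrict $n$ to multiples of $p_1\cdots p_m$. By A(2), $Q_n$ is asymptotic to a positive multiple of $e^{n(h-h_{\rm top}(A))}$. By recurrence of torus rotations, every term of this sequence, including $Q_0$, is a limit point of it. This forces $h=h_{\rm top}(A)$ and $Q_0\neq0$. So the product is empty, and $A$ is hyperbolic.

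Now A(2) gives $\sum_{p_i\mid n}p_i=1$ for all large $n$. Thus $m=1$ and $p_1=1$. The Anosov map $A$ has an entropy gap and the same invariants, so A(3) applies. ∎

## 8. Proof of Theorem C

Let $\mathcal N$ be the set of $f$-invariant measures $\mu$ such that either $\int\alpha_n\,d\mu\ge0$ for all $n$, or $\int\beta_n\,d\mu\ge0$ for all $n$. This set is compact. Under (H), it contains no MME.

**Lemma 7.** *If $h>0$ and $f$ has no $C^r$ entropy gap, then there are $g_j\to f$ in $C^r$ and $g_j$-invariant measures $\nu_j\to\mu\in\mathcal N$ with $\liminf h(g_j,\nu_j)\ge h$.*

*Proof.* Negate the definition with $N=j!$, $\chi=N/j$, $h_*=h-1/j$ and shrinking neighborhoods. Along a subsequence the same inequality fails, say the first. Subadditivity gives $n^{-1}\int\alpha_n^{g_j}\,d\nu_j>-1/j$ for $n\le j$. Pass to a limit. ∎

**The smooth case.** The Yomdin–Newhouse theorem [Yo, Ne] states that, for $g_j\to f$ in $C^r$ and invariant measures $\nu_j\to\mu$,
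$$\limsup h(g_j,\nu_j)\le h(f,\mu)+C(f)/r.$$
In particular, entropy is upper semicontinuous for the $C^\infty$ map $f$. Under (H), it is therefore bounded away from $h$ on $\mathcal N$. Lemma 7 gives the gap for all large $r$.

For $C^\infty$ maps, Buzzi's Ruelle–Newhouse inequality [Bu2] states that
$$h(f,\mu)\le h^k(f)+\lambda_{k+1}^++\dots+\lambda_d^+,$$
where $\lambda_1\ge\dots\ge\lambda_d$ are the exponents of the ergodic measure $\mu$. Apply it to $f$ with $k=u-1$ and to $f^{-1}$ with $k=s-1$. This shows that entropy-hyperbolicity implies (H).

**Case (3).** Here entropy is jointly upper semicontinuous in the map and the measure for the $C^1$ topology [LVY; MPP, Theorem 4.3]. Apply Lemma 7.

**Case (2).** Choose $h_0<h_*<h$ so that the stated norms are less than $e^{Nh_0}$ for all $g$ near $f$. Let $\nu$ be ergodic with $h(g,\nu)>h_*$.

By Ruelle's inequality for $g$ and $g^{-1}$, the measure $\nu$ has at least $u$ positive and at least $s$ negative exponents. Its positive exponents are therefore those along $F_g$, and
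$$\int\log\big|\det Dg^N|_{F_g}\big|\,d\nu>Nh_*.$$
An invertible linear map $T$ in dimension $u$ satisfies $\|T^{-1}\|=\|\wedge^{u-1}T\|/|\det T|$. Hence $\int\beta_N^g\,d\nu\le N(h_0-h_*)<0$. The same argument for $g^{-1}$ treats $\alpha_N^g$.

**Case (1).** Let $f$ be a deformation of the Anosov map $f_0$, with parameters less than $t$. Its strong support $B$ is a union of a fixed number of balls of radius less than $t$. We have $\alpha_1,\beta_1\le\gamma<t$ everywhere. Outside $B$, we have $\alpha_1,\beta_1\le-\lambda$, where $\lambda>0$ depends only on $f_0$.

By [BF, §§4 and 6.2], there is a semiconjugacy $\pi$ onto $f_0$, tending to the identity as $t\to0$, such that
$$h(f,\mu)\le h(f_0,\pi_*\mu)+d\gamma.$$
The argument there applies to every ergodic measure, and hence to every invariant measure.

Take an admissible triple with $a+\kappa\le2\gamma$ and $b+\kappa\le2\gamma$. By Lemma 1(i), for $g$ near $f$, an $(n,\varepsilon)$-Bowen ball is covered by $O(e^{4d\gamma n})$ Bowen balls of any fixed smaller radius. Indeed, it suffices to record the initial and final positions with precision of order $e^{-2\gamma n}$. Bowen's inequality [Bo] then gives $h(g,\nu)\le h(g,\nu,\mathcal P)+4d\gamma$ when $\operatorname{diam}\mathcal P<\varepsilon$.

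If the gap failed, the measure $\mu$ of Lemma 7 would therefore satisfy
$$h(f_0,\pi_*\mu)\ge h_{\rm top}(f_0)-5d\gamma.$$
As $t\to0$, all such measures $\mu$ approach the unique MME of $f_0$, which has no atoms. So $\mu(B)\to0$ uniformly. For small $t$, both $\int\alpha_1\,d\mu$ and $\int\beta_1\,d\mu$ are then negative, contradicting $\mu\in\mathcal N$. ∎

## 9. Proof of Theorem D

Take $A\in SL(3,\mathbb Z)$ with a real eigenvalue $\lambda>1$ and a nonreal pair of eigenvalues. In suitable Euclidean coordinates $(y,z)\in\mathbb R^2\times\mathbb R$, we have $A(y,z)=(By,\lambda z)$, where $B$ is a similarity of ratio $\lambda^{-1/2}$.

**A local modification.** Suppose a map has the linear form $(B'y,\lambda'z)$ near $0$. Let $(B_t)_{0\le t\le1}$ be a compactly supported isotopy starting at $B'$, with $\sup\|DB_t\|<\lambda'$. Replace the map near $0$ by
$$\big(\sigma B_{\theta(z)}(y/\sigma),\ \lambda'z\big).$$
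Here $\theta$ is a bump function of small support, equal to $1$ near $0$, and $\sigma$ is then chosen very small. The derivative is block diagonal up to $O(\sigma)$. The cone field $|y|\le|z|$ therefore stays strictly invariant, and we keep a dominated splitting with $u=1$. The same construction works with the roles of $y$ and $z$ exchanged, provided the $z$-derivative stays above $\|B'\|$.

**The construction.** First use $B_t(y)=e^{t\eta(|y|)}By$, where $\eta$ decreases slowly, as a function of $\log|y|$, from the constant $\frac34\log\lambda$ to $0$. The resulting map $f_1$ has a linear source at $0$ and satisfies $\sup\|Df_1^{-1}\|<\lambda$. Every diffeomorphism homotopic to $A$ factors onto $A$, so has entropy at least $\log\lambda$. Theorems C(2) and B now give $h_{\rm top}(f_1)=\log\lambda$.

Take a small open cylinder $W$ around $0$ on which $f_1$ is linear. The remaining modifications are supported in $f_1^{-1}(W)\subset W$.

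The planar part of $f_1$ at $0$ is the time-one map of a linear vector field. Choose a planar field equal to it outside a disk, with a homoclinic loop at a locally linear saddle of exponents $\pm\Gamma$, where $\Gamma>r\log\lambda$. Convex interpolation of the fields gives a compactly supported isotopy of their time-one maps.

Modify the $z$-map, fixing $0$ and keeping its derivative above $\lambda^{1/2}$, so that its constant slope near $0$ exceeds all derivatives of this isotopy. Then insert the isotopy. Call the result $f$.

Since $f^{-1}(W)\subset W$, each ergodic measure is carried by $W$ or by its complement. Inside $W$, the quantity $|z|$ is expanded. So an invariant measure there lives on $z=0$, where $f$ is the time-one map of a planar flow, and has zero entropy. Invariant measures outside $W$ are $f_1$-invariant. Hence $h_{\rm top}(f)=\log\lambda$.

**The splitting is entropy-hyperbolic.** Clearly $h^0(f)=0$. Choose $1<\lambda_1<\lambda_2<\lambda$ and a continuous function $\psi>\log^+\|Df^{-1}\|$ with $\psi\le\log\lambda_1$ outside $W$.

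Consider an $(n,\varepsilon')$-separated set for $f^{-1}$ on a smooth curve, with $\varepsilon'$ small. Its points with $S_n\psi\le n\log\lambda_2$ are at mutual distance at least $\varepsilon'\lambda_2^{-n}$. There are thus $O(\lambda_2^n)$ of them.

By (M), the growth rate of the other points is at most the entropy of an invariant measure with $\int\psi\ge\log\lambda_2$. Such measures give $W$ a mass bounded below, so their entropies are bounded away from $\log\lambda$. Therefore $h^1(f^{-1})<h_{\rm top}(f)$.

**The map is not stable.** We use the classical perturbation of a homoclinic connection; see [DN]. Along an arc of the loop, insert $k$ oscillations whose amplitude is a large constant times $e^{-\Gamma n}$. This creates a horseshoe with at least $k$ branches for an iterate $n+O(1)$. The perturbation has $C^r$ size $O(k^re^{-\Gamma n})$, and it extends to $\mathbb T^3$ by a fixed bump function in $z$.

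Take $k=\lfloor e^{\Gamma n/r}/n\rfloor$. The perturbed maps converge to $f$ in $C^r$, and their entropies have lower limit at least $\Gamma/r>\log\lambda$. Entropy-conjugacy preserves topological entropy, so $f$ is not entropically $C^r$-stable. ∎
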